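\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,esint}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title[Time horizon of effective models for waves]{The Time Horizon of Effective Models for the Wave Equation in Random Media}
\author{Claude}
\date{Autonomous unpublished manuscript}

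\begin{abstract}
We determine for how long acoustic waves in a random medium with correlation length $\eps$ can be described by a coarse model that is independent of the realization. The coefficient is bounded and measurable, has arbitrary contrast, and is generated locally from independent random variables. In dimension $d\le3$ we prove that a constant-coefficient equation has mean-square error $O(\eps^{-\delta}(\eps^{\min\{d,2\}}+\eps^dt))$ at time $t$, for every $\delta>0$. This equation is the classical homogenized one for $d\le2$ and a fourth-order dispersive one for $d=3$. For the random checkerboard we prove a matching lower bound, which shows that every deterministic model has an error of order one on $[0,\eps^{-d}]$. The time horizon of homogenization is therefore the Rayleigh scattering time $\eps^{-d}$, whereas corrector-based estimates stop at $\eps^{-d/2}$.
\end{abstract}
\maketitle

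\section{Introduction}

A wave in a medium with features of size $\eps\ll1$ is expensive to simulate, and the expense grows with the distance it travels. Coarse models reduce this cost in one of two ways. They either encode the given coefficient in a problem-adapted basis, or they replace it by a few effective constants. The second way is far cheaper, but it is accurate only for a limited time. This paper determines that time for random media.

The first way includes the localized orthogonal decomposition (LOD) method \cite{MP14}, applied to waves in \cite{AH17}. Krumbiegel and Maier \cite{KM25} analyzed its higher-order version \cite{Mai21} for the wave equation and found that the order is limited to two for rough coefficients. Enriched corrections have since removed this limitation \cite{KKMW26}. These methods need no structure in the coefficient. In return, they solve fine-scale problems wherever the wave goes, and they do so again for each realization of a random medium. For elliptic problems one can avoid the repetition by averaging the coarse operator \cite{FGP21}. For waves it matters how the resulting error accumulates in time.

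The second way is well understood for periodic media. The homogenized equation loses its accuracy at times of order $\eps^{-2}$, and dispersive corrections of increasing order restore it up to any negative power of $\eps$ \cite{SS91,DLS14,BG19,ALR22}. Long-time multiscale methods are built on these corrections \cite{AGS14,AH17b}. In random media, correctors exist only up to order about $d/2$. The estimates of Benoit and Gloria \cite{BG19} and of Duerinckx, Gloria and Ruf \cite{DGR24} accordingly do not reach beyond $t\sim\eps^{-d/2}$. For $d=3$ this is earlier than the onset of dispersion. Rayleigh's scattering law predicts the much longer time $\eps^{-d}$; see \cite{She06}. Sch\"affner and Schweizer \cite{SchS} bound the critical time for $d=1$ and identify it as $\eps^{-1}$ for media with matched impedance. Kinetic times have also been reached for weak disorder \cite{LS07}. To our knowledge, the prediction has not been proved for $d\ge2$ at fixed contrast.

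We prove it here. Let $u_\eps$ be the wave in the random medium and $\bar u_\eps$ the solution of the effective equation \eqref{eq:eff} below. Theorem~\ref{thm:upper} and, for the random checkerboard, Theorem~\ref{thm:lower} give
\begin{equation}\label{eq:intro}
\min\{1,\eps^dT\}\;\lesssim\;\sup_{t\le T}\E\|u_\eps(t)-\bar u_\eps(t)\|_{L^2}^2\;\lesssim\;\eps^{-\delta}\big(\eps^{\min\{d,2\}}+\eps^dT\big)
\end{equation}
for $T\ge1$ and every $\delta>0$. Up to a term of order $\eps^2$, the lower bound holds for every deterministic function in place of $\bar u_\eps$. Thus an effective equation of order at most four suffices almost until $\eps^{-d}$. From then on, no increase of the order helps, and a coarse model has to depend on the realization.

For the upper bound we eliminate the fine scales by a frequency-dependent variant of the LOD. What remains is a coarse operator with fluctuations of size $\eps^{d/2}$, to which weak-disorder arguments apply. The idea of controlling a Born series by matrix concentration and the dispersion of the free flow comes from the work of Black, Drogin and Hern\'andez \cite{BDH25} on the Anderson model; see also \cite{SSW02}. We combine it with the sensitivity estimates of stochastic homogenization \cite{GO11}. A doubling of the order from $d/2$ to $d$ is known for ensemble averages of elliptic problems \cite{Due23}. The lower bound uses the classical device of bounding a variance by single-site contributions, as in \cite{Weh97}.

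Section~\ref{sec:model} introduces the setting, the coarse operator and the effective equation. Section~\ref{sec:error} proves the upper bound, and Section~\ref{sec:example} proves the lower bound.

\section{A higher-order effective model}\label{sec:model}

\subsection{Model problem}
Let $d\in\{1,2,3\}$, $d_*=\min\{d,2\}$, $Y=[0,1)^d$, and $0<\alpha\le\beta$.

\begin{assumption}\label{ass}
There are independent, identically distributed random variables $(Z_n)_{n\in\Z^d}$ with values in a Polish space such that
\[
A(n+y)=\mathcal A\big(y,(Z_{n+n'})_{|n'|_\infty\le1}\big),\qquad n\in\Z^d,\ y\in Y.
\]
Here $\mathcal A$ is measurable, and its values are real symmetric matrices with eigenvalues in $[\alpha,\beta]$.
\end{assumption}

This covers random checkerboards, Poisson inclusions and periodic media, with arbitrarily rough patterns inside the cells. Put $A_\eps=A(\cdot/\eps)$ and $L_\eps=-\ddiv(A_\eps\nabla\,\cdot\,)$. We consider
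\begin{equation}\label{eq:wave}
\ddot u_\eps+L_\eps u_\eps=0\quad\text{in }(0,\infty)\times\R^d,\qquad u_\eps(0)=g,\quad\dot u_\eps(0)=0,
\end{equation}
so that $u_\eps(t)=\cos(t\sqrt{L_\eps})g$. Other data are discussed in Remark~\ref{rem:data}. Waves propagate with speed at most $\sqrt\beta$, so the propagator also acts on locally square integrable functions.

We write $e_k(x)=e^{\ii k\cdot x}$ and $D=-\ii\nabla$, and $\hat g$ is the unitary Fourier transform. Constants hidden in $\lesssim$, $\simeq$ and $O(\cdot)$ may depend on $d,\alpha,\beta$, the law of $A$, and fixed exponents. They never depend on $\eps$, on time, or on the period $\Lambda$ introduced below.

We use two results from homogenization theory.
\begin{itemize}
\item[(H1)] There is a constant matrix $\bar A$ such that, almost surely, $L_\eps\to-\ddiv(\bar A\nabla\,\cdot\,)$ in the strong resolvent sense \cite{JKO94}.
\item[(H2)] There is a random variable $\mathcal X\ge1$, all of whose moments are finite, such that $\fint_{B_r}|\nabla h|^2\lesssim\fint_{B_R}|\nabla h|^2$ whenever $\mathcal X\le r\le R$ and $\ddiv(A\nabla h)=0$ in $B_R$.
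\end{itemize}
Property (H2) is the large-scale Lipschitz estimate \cite{AS16}, \cite[Thm.~3.3]{AKM19}, applied after a dilation that makes the range of dependence one. For $d=1$ it is immediate, since $Ah'$ is constant.

\subsection{Coarse-scale operator}
Let $\Lambda\in\eps\N$ with $\Lambda\ge8\eps$. We periodize the medium by reading the index of $Z_n$ modulo $\Lambda/\eps$. On every cube of side at most $\Lambda-4\eps$, the periodized coefficient has the same law as $A_\eps$, and we use the same symbol for it.

For $\xi\in\R^d$, let $\cH_\xi$ be the space of $v\in L^2_{\rm loc}(\R^d)$ such that $\bar e_\xi v$ is $\Lambda$-periodic. Its inner product is $\langle v,w\rangle=\fint_{\Lambda Y}v\bar w$, and its norm is $\|\cdot\|$. The functions $e_k$ with $k\in\xi+\frac{2\pi}\Lambda\Z^d$ form an orthonormal basis, and $\cH_k=\cH_\xi$ for these $k$. Let $L$ be the self-adjoint operator on $\cH_\xi$ given by the periodized coefficient, and let $R(z)=(L-z)^{-1}$.

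Fix an even $q\in C_c^\infty(B_2)$ with $0\le q\le1$ and $q=1$ on $B_1$, and put $Q=q(D)$. With $z_0=\frac14\min\{\alpha,1\}$ we have
\begin{equation}\label{eq:coerc}
\alpha|k|^2+q(k)^2\ge2z_0(1+|k|^2).
\end{equation}
For complex $z$ with $|z|\le z_0$ we may therefore define
\[
S(z)=(L+Q^2-z)^{-1},\qquad M(z)=QS(z)Q,\qquad m(k,z)=\E\langle S(z)e_k,e_k\rangle,
\]
and $\|S(z)F\|+\|\nabla S(z)F\|\lesssim\|F\|$. We regard $M(z)$ as a matrix on the coarse space $X=\operatorname{span}\{e_k\in\cH_\xi:|k|<2\}$. The identity $R-S=SQ^2R$ gives
\begin{equation}\label{eq:feshbach}
(1-M(z))^{-1}=1+QR(z)Q\quad\text{on }X,\qquad\operatorname{Im}z\ne0 .
\end{equation}
The law of the medium is invariant under translations in $\eps\Z^d$. Hence $\E S(z)e_k$ is $e_k$ times an $\eps$-periodic function. For $\eps\le1$ it follows that $\E M(z)$ is diagonal, with entries $q(k)^2m(k,z)$.

\begin{remark}
The function $S(0)Qv$ minimizes $\langle A_\eps\nabla w,\nabla w\rangle+\|Qw-v\|^2$, and the minimum is $\langle(1-M(0))v,v\rangle$. So $1-M(0)$ is an LOD stiffness matrix in which the constraint is imposed by a penalty, as in \cite{CEL18}. The higher Taylor coefficients of $S(z)Q$ in $z$ play the role of the enrichments in \cite{KKMW26}.
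\end{remark}

\subsection{Effective equation}
Let $a(k)=k\cdot\bar Ak$. For $d=3$ we construct in Lemma~\ref{lem:poly} a real homogeneous polynomial $b$ of degree four that depends only on the law of $A$. For $d\le2$ we put $b=0$. Fix $\varkappa\ge0$ with $b(k)\le\varkappa|k|^2a(k)$ for all $k$. The effective equation is
\begin{equation}\label{eq:eff}
(1-\varkappa\eps^2\Delta)\big(\ddot{\bar u}_\eps-\ddiv(\bar A\nabla\bar u_\eps)\big)=\eps^2b(D)\bar u_\eps,\qquad\bar u_\eps(0)=g,\quad\dot{\bar u}_\eps(0)=0 .
\end{equation}
For $d\le2$ this is the classical homogenized equation. For $d=3$ it has the Boussinesq form known from periodic media \cite{DLS14}. Its solution is
\begin{equation}\label{eq:omega}
\bar u_\eps(t)=\cos\big(t\,\omega(\eps D)/\eps\big)g,\qquad\omega(k)^2=a(k)-\frac{b(k)}{1+\varkappa|k|^2}\ge0 .
\end{equation}

\section{Stability and error analysis}\label{sec:error}

We first reduce the error to that of a single plane wave. We then show that the coarse operator is stable under local changes of the medium, and finally we prove the error estimate.

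\subsection{Spectral representation}
Let $\mu_\xi$ be the probability measure on $[0,\infty)$ given by $\int f\dd\mu_\xi=\E\langle f(L)e_\xi,e_\xi\rangle$. For the medium without periodization and for $w\in\R$, define
\begin{align*}
\cC_\eps(t,\xi)&=\E\fint_{\eps Y}\bar e_\xi\,\cos(t\sqrt{L_\eps})e_\xi\dd x,\\
\cE_\eps(t,\xi,w)&=\tfrac12+\tfrac12\cC_\eps(2t,\xi)-2w\,\cC_\eps(t,\xi)+w^2 .
\end{align*}
These quantities are continuous in $\xi$, and they depend on $(\eps,t,\xi)$ only through $(t/\eps,\eps\xi)$.

\begin{lemma}[Spectral representation]\label{lem:rep}
If $\Lambda\ge4\sqrt\beta\,t+8\eps$, then
\begin{equation}\label{eq:rep}
\cC_\eps(t,\xi)=\int\cos(t\sqrt\nu)\dd\mu_\xi(\nu),\qquad\cE_\eps(t,\xi,w)=\int\big(\cos(t\sqrt\nu)-w\big)^2\dd\mu_\xi(\nu).
\end{equation}
If $\hat g$ is supported in $\Omega_\eps=(-\pi/\eps,\pi/\eps)^d$, then the Fourier transform of $\E u_\eps(t)$ equals $\cC_\eps(t,\cdot)\hat g$ on $\Omega_\eps$. Moreover, for every bounded real function $w$,
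\begin{equation}\label{eq:plancherel}
\E\|u_\eps(t)-w(D)g\|_{L^2}^2=\int\cE_\eps(t,\xi,w(\xi))\,|\hat g(\xi)|^2\dd\xi .
\end{equation}
\end{lemma}

\begin{proof}
Up to time $2t$, the solution in one cell depends only on the coefficient within distance $2\sqrt\beta\,t$. Its law is therefore unchanged by periodization. Stationarity and $\cos^2s=\frac12(1+\cos2s)$ give \eqref{eq:rep}.

The operator $\E\cos(t\sqrt{L_\eps})$ has finite range and commutes with translations in $\eps\Z^d$. It maps $e_\xi$ to $e_\xi$ times an $\eps$-periodic function with mean $\cC_\eps(t,\xi)$. The other Fourier modes of this periodic function shift $\xi\in\Omega_\eps$ out of $\Omega_\eps$. This proves the second claim for smooth $\hat g$, and then for all $g$ by density. For \eqref{eq:plancherel}, expand the square and apply the second claim at the times $t$ and $2t$.
\end{proof}

\begin{lemma}[Frequency resolution]\label{lem:cos}
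For all $s,s'\ge0$ and $T>0$,
\[
\frac1T\int_0^T(\cos ts-\cos ts')^2\dd t\gtrsim\min\{1,T^2(s+s')^2\}\,\min\{1,T^2(s-s')^2\}.
\]
\end{lemma}

\begin{proof}
The integrand equals $4\sin^2(t(s+s')/2)\sin^2(t(s-s')/2)$. There is an absolute constant $c>0$ such that, for every $y\ge0$, the inequality $|\sin(yx)|\ge c\min\{1,y\}$ holds on three quarters of the interval $0\le x\le1$. Apply this to both factors.
\end{proof}

\subsection{Stability}
Until the proof of Theorem~\ref{thm:upper}, $\eps$ is a sufficiently small power of $\frac12$ and
\[
\Lambda=\eps^{-d-1}.
\]
The index $n$ runs through the $(\Lambda/\eps)^d$ cells of one period. A superscript $n$ indicates that $Z_n$ has been replaced by an independent copy. This changes the coefficient only on the periodic copies of $Y_n^*=\eps(n+[-1,2)^d)$, whose indicator function we denote by $\chi_n$. For $F,G\in\cH_\xi$, the resolvent identity reads
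\begin{equation}\label{eq:sens}
\langle(S(z)-S^n(z))F,G\rangle=\langle(A_\eps^n-A_\eps)\nabla S^n(z)F,\nabla S(\bar z)G\rangle .
\end{equation}
The same identity holds with $S$ and $S^n$ interchanged on the right-hand side.

Let $B^l$ be the ball of radius $2^{-l}$ about $\eps n$, for $0\le l\le l_0$, where $2^{-l_0}=4\eps$. Let $\Gamma_n\ge1$ be the smallest constant such that
\[
\|\nabla h\|_{L^2(Y_n^*)}^2\le\Gamma_n(2^l\eps)^d\|\nabla h\|_{L^2(B^l)}^2
\]
for all these $l$ and all $h$ with $\ddiv(A_\eps\nabla h)=0$ in $B^l$. The law of $\Gamma_n$ is unchanged by periodization and by resampling. Without periodization, (H2) gives $\Gamma_0\lesssim\mathcal X^d$. Hence every moment of $\Gamma_n$ is bounded uniformly in $\eps$. We put $\sigma^2=\eps^{d_*}|\log\eps|^2$.

\begin{lemma}[Local stability]\label{lem:local}
For $|z|\le z_0$ and $F\in\cH_\xi$,
\begin{align}
\|\chi_n\nabla S(z)F\|^2&\lesssim\Gamma_n\,\sigma^2\|F\|^2,\label{eq:loc2}\\
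\|\chi_n\nabla S(z)F\|^2&\lesssim\Gamma_n\,(\eps/\Lambda)^d\|F\|_{L^\infty}^2.\label{eq:locinf}
\end{align}
\end{lemma}

\begin{proof}
Let $v=S(z)F$. Then $-\ddiv(A_\eps\nabla v)=\tilde F$ with $\tilde F=F+zv-Q^2v$. Let $w_l\in H^1_0(B^l)$ solve the same equation in $B^l$, so that $\|\nabla w_l\|_{L^2(B^l)}\lesssim2^{-l}\|\tilde F\|_{L^2(B^l)}$. The functions $v-w_0$ and $w_{l-1}-w_l$ solve the homogeneous equation in $B^0$ and $B^l$, respectively. Writing $v$ as their sum plus $w_{l_0}$ gives
\begin{equation}\label{eq:tele}
\|\nabla v\|_{L^2(Y_n^*)}\lesssim\Gamma_n^{1/2}\eps^{d/2}\Big(\|\nabla v\|_{L^2(B^0)}+\sum_{l=0}^{l_0}2^{l(d/2-1)}\|\tilde F\|_{L^2(B^l)}\Big).
\end{equation}
Since $\|\nabla v\|+\|\tilde F\|\lesssim\|F\|$, this implies \eqref{eq:loc2}.

For \eqref{eq:locinf}, fix $x_0\in\R^d$ and let $\varphi(x)=(1+\theta^2|x-x_0|^2)^{-d/2}$ with $0<\theta\le1$. Test the equation on $\R^d$ with $\varphi^2\bar v$ and put $w=\varphi v$. We have
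\[
\operatorname{Re}\int A_\eps\nabla v\cdot\nabla(\varphi^2\bar v)=\int A_\eps\nabla w\cdot\nabla\bar w-\int(A_\eps\nabla\varphi\cdot\nabla\varphi)|v|^2,\qquad|\nabla\varphi|\le d\theta\varphi .
\]
Further, $|\varphi(x)/\varphi(y)-1|\lesssim\theta(1+|x-y|)^{d+1}$, and $Q^2$ is convolution with a Schwartz function. So $\varphi Q^2\varphi^{-1}-Q^2$ has norm $O(\theta)$ on $L^2(\R^d)$. With \eqref{eq:coerc} we obtain
\[
(z_0-C\theta)\|w\|_{H^1(\R^d)}^2\le\|\varphi F\|_{L^2(\R^d)}\|w\|_{L^2(\R^d)} .
\]
Fixing $\theta$ small gives $\|v\|_{H^1(B_1(x_0))}\lesssim\|F\|_{L^\infty}$ for every $x_0$. Hence $\|Q^2v\|_{L^\infty}\lesssim\|F\|_{L^\infty}$, and Sobolev's inequality yields $\|\tilde F\|_{L^6(B^0)}\lesssim\|F\|_{L^\infty}$. Thus $\|\tilde F\|_{L^2(B^l)}\lesssim2^{-ld/3}\|F\|_{L^\infty}$. Since $d/2-1-d/3<0$, the sum in \eqref{eq:tele} is $O(\|F\|_{L^\infty})$.
\end{proof}

The next lemma extracts a real dispersion relation from the averaged coarse operator.

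\begin{lemma}[Dispersion relation]\label{lem:disp}
There are $\kappa\in(0,1]$, independent of $\eps$, and even real functions $\lambda_\eps$ on $\{|k|\le\kappa\}$ with the following properties. Each derivative of $\lambda_\eps$ is bounded uniformly in $\eps$, we have $\lambda_\eps(k)\simeq|k|^2$ and $\nabla^2\lambda_\eps\ge\alpha/2$, and
\begin{equation}\label{eq:factor}
|m(k,z)|\simeq1,\qquad\frac1{m(k,z)}-1=(\lambda_\eps(k)-z)\big(1+O(\sigma^2)\big)
\end{equation}
for $|k|\le\kappa$ and $|z|\le z_0/2$.
\end{lemma}

\begin{proof}
Since $-\alpha\Delta\le L\le-\beta\Delta$ and inversion reverses order,
\begin{equation}\label{eq:mono}
(\beta|k|^2+q(k)^2)^{-1}\le m(k,0)\le(\alpha|k|^2+q(k)^2)^{-1}.
\end{equation}
Conjugation by $e_k$ turns the form of $L+Q^2-z$ into
\[
\langle A_\eps(\nabla+\ii k)\psi,(\nabla+\ii k)\phi\rangle+\langle(q(D+k)^2-z)\psi,\phi\rangle
\]
on periodic $H^1$-functions. For $|k|\le2$ and $|z|\le z_0$ this form is uniformly coercive, and its derivatives in $(k,z)$ are uniformly bounded. So $m$ is smooth in $k$ and holomorphic in $z$, with uniformly bounded derivatives. For real $z$ it is real, and complex conjugation shows that it is even in $k$.

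Now let $|k|\le1$ and $S=S(0)$. The Efron--Stein inequality, \eqref{eq:sens} and Lemma~\ref{lem:local} give
\[
\E\|Se_k-\E Se_k\|^2\le\sum_n\E\|(S-S^n)e_k\|^2\lesssim\sum_n\sigma^2(\eps/\Lambda)^d\,\E[\Gamma_n\Gamma_n^n]\lesssim\sigma^2 .
\]
The function $\E Se_k-m(k,0)e_k$ contains only frequencies of modulus at least $\pi/\eps$, and its gradient is bounded in norm. Its norm is therefore $O(\eps)$. We conclude that
\[
\E\|(S-m(k,0))e_k\|^2\lesssim\sigma^2 .
\]
In other words, the averaged spectral measure of $S$ with respect to $e_k$ has mean $m(k,0)\simeq1$ and variance $O(\sigma^2)$. It is supported in $[0,1/(2z_0)]$, and $m(k,z)$ is the integral of $y/(1-zy)$ against it. Taylor expansion in $y$ about the mean gives $|m(k,z)|\simeq1$ and
\[
\frac1{m(k,z)}=\frac1{m(k,0)}-z+h(k,z),\qquad|h(k,z)|\lesssim\sigma^2,\quad h(k,0)=0,
\]
for $|z|\le z_0$. By Cauchy's estimate, $|\partial_zh|\lesssim\sigma^2$ for $|z|\le z_0/2$.

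By \eqref{eq:mono}, $1/m(k,0)-1\in[\alpha|k|^2,\beta|k|^2]$. If $\beta|k|^2\le z_0/4$, the equation $m(k,z)=1$ therefore has a unique solution $\lambda_\eps(k)$ in $|z|\le z_0/2$. It is real, lies in $[\alpha|k|^2/2,2\beta|k|^2]$, and satisfies \eqref{eq:factor}. The implicit function theorem bounds its derivatives. Finally, $\nabla^2\lambda_\eps(0)\ge\alpha$, so $\nabla^2\lambda_\eps\ge\alpha/2$ on a ball of fixed radius $\kappa$.
\end{proof}

\subsection{Error estimate for the effective equation}

\begin{theorem}[Error of the effective equation]\label{thm:upper}
Suppose that Assumption~\ref{ass} holds. Let $u_\eps$ solve \eqref{eq:wave} and let $\bar u_\eps$ solve \eqref{eq:eff}. For every $\delta>0$ there is a constant $C_\delta$ such that
\[
\E\|u_\eps(t)-\bar u_\eps(t)\|_{L^2(\R^d)}^2\le C_\delta\,\eps^{-\delta}\big(\eps^{\min\{d,2\}}+\eps^dt\big)\|g\|_{H^{(d+1)/2}(\R^d)}^2
\]
for all $\eps\in(0,1]$, $t\ge0$ and $g\in H^{(d+1)/2}(\R^d)$.
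\end{theorem}

The proof needs three lemmas. Fix $\gamma\in(0,\frac1{10}]$ and put $\rho=\eps^\gamma$. The smallness required of $\eps$ may now depend on $\gamma$. Consider
\begin{equation}\label{eq:range}
\rho/8\le|\xi|\le8\rho,\qquad\eps^d\rho^{-3}\le\eta\le\rho,\qquad z=\lambda_\eps(\xi)+\ii\eta .
\end{equation}
On the coarse space $X\subset\cH_\xi$, let $W$ be the diagonal matrix with entries $|r_k|^{1/2}$, where $r_k=(1-q(k)^2m(k,z))^{-1}$. Set
\[
V=W\big(M(z)-\E M(z)\big)W,\qquad\vartheta=\eps^d\rho^{-2}\eta^{-1}\le\rho .
\]
The trivial bound for $V$ is the size of the fluctuation, about $\eps^{d/2}$, times $\|W\|^2\simeq\eta^{-1}$. The next lemma replaces $\eta^{-1}$ by $\eta^{-1/2}$, and this gain squares the time horizon.

\begin{lemma}[Fluctuation of the coarse operator]\label{lem:fluct}
Under \eqref{eq:range}, $\E\|V\|^{2p}\lesssim\vartheta^p$ for every fixed $p\in\N$.
\end{lemma}

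\begin{proof}
We first show that the $r_k$ are well defined and satisfy
\begin{equation}\label{eq:dos}
\max_k|r_k|\lesssim\eta^{-1},\qquad\Lambda^{-d}\sum_k|r_k|\lesssim\rho^{-1}|\log\eps| ,
\end{equation}
where $k$ runs through the frequencies in $X$. For $\kappa\le|k|<2$, \eqref{eq:mono} gives $1-q(k)^2m(k,0)\gtrsim1$. Since $|z|\lesssim\rho$, we get $|r_k|\lesssim1$ for these $k$. For $|k|\le\kappa$, \eqref{eq:factor} gives $|r_k|\simeq|\lambda_\eps(k)-z|^{-1}\le\eta^{-1}$.

Because $\Lambda^{-1}\le\eta$, the quantity $|\lambda_\eps(k)-z|$ changes by a bounded factor across a lattice cell. We may thus replace the sum by an integral. On each ray $k=s\theta$ with $|\theta|=1$, the function $\lambda_\eps$ has derivative at least $\alpha s/2$ and takes the value $\lambda_\eps(\xi)$ at some $s_*\simeq\rho$. Hence
\[
|\lambda_\eps(s\theta)-z|\gtrsim\rho|s-s_*|+\eta .
\]
Integration in polar coordinates proves \eqref{eq:dos}.

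For $v\in X$ we have $\|QWv\|_{L^\infty}^2\le\|v\|^2\sum_k|r_k|$. So \eqref{eq:locinf} and \eqref{eq:dos} bound the operator norm
\[
\|\chi_n\nabla S^n(z)QW\|^2\lesssim\Gamma_n^n\,\eps^d\rho^{-1}|\log\eps| ,
\]
and likewise with $\bar z$. Let $T_n=W(M(z)-M^n(z))W$. By \eqref{eq:sens},
\[
\|T_n^*v\|^2\lesssim\Gamma_n^n\,\eps^d\rho^{-1}|\log\eps|\;\|\chi_n\nabla S(\bar z)QWv\|^2 .
\]
The last factor does not involve the resampled variable, and its sum over $n$ is $O(\|Wv\|^2)=O(\eta^{-1}\|v\|^2)$. The second form of \eqref{eq:sens} gives the same bound for $T_nv$. Therefore
\begin{equation}\label{eq:proxy}
\Big\|\sum_n\E[T_nT_n^*+T_n^*T_n\mid Z]\Big\|\lesssim\frac{\eps^d|\log\eps|}{\rho\,\eta}\,\max_n\E[\Gamma_n^n\mid Z].
\end{equation}

We now use the matrix Efron--Stein inequality \cite[Thm.~4.2]{PMT16} in the following form. If $H$ is a bounded Hermitian $N\times N$ matrix function of finitely many independent variables $Z=(Z_n)$, then
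\[
\E\|H-\E H\|^{2p}\le C_p\,N\;\E\Big\|\sum_n\E[(H-H^n)^2\mid Z]\Big\|^p .
\]
Apply it to the Hermitian block matrix with zero diagonal blocks and off-diagonal blocks $WMW$ and $(WMW)^*$. Here $N\lesssim\Lambda^d$. Bounding the $p$-th power of the maximum in \eqref{eq:proxy} by a sum, we obtain
\[
\E\|V\|^{2p}\lesssim\Lambda^d(\Lambda/\eps)^d\big(\rho|\log\eps|\big)^p\,\vartheta^p .
\]
The prefactor is bounded once $p$ is large in terms of $\gamma$. Smaller $p$ follow from H\"older's inequality.
\end{proof}

\begin{lemma}[Plane-wave error]\label{lem:plane}
For $\rho/8\le|\xi|\le8\rho$ and all $t\ge0$,
\[
\cE_\eps\Big(t,\xi,\cos\big(t\sqrt{\lambda_\eps(\xi)}\big)\Big)\lesssim\rho^{-4}\big(\eps^{d_*}+\eps^dt\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rep}, the left-hand side is at most $4$. We may therefore assume $1+t\le\eps^{-d}\rho^4$. Then $\eta=\rho/(1+t)$ satisfies \eqref{eq:range}, and \eqref{eq:rep} applies with $\Lambda=\eps^{-d-1}$.

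Let $U$ be the diagonal unitary matrix with entries $r_k/|r_k|$. Then $1-M=W^{-1}(U^*-V)W^{-1}$, and
\[
(U^*-V)^{-1}=U+UVU+UV(U^*-V)^{-1}VU .
\]
The second term has mean zero. The inverse in the third term has norm at most $2$ if $\|V\|\le\frac12$. It always has norm $O(\eta^{-1})$, by \eqref{eq:feshbach} and $\|W^{-1}\|\lesssim1$. Choose $p$ with $\rho^{p-1}\le\eps^d$. Lemma~\ref{lem:fluct} gives
\[
\|\E(U^*-V)^{-1}-U\|\lesssim\E\|V\|^2+\eta^{-1}\E\|V\|^{2p}\lesssim\vartheta .
\]
Take the diagonal entry at $\xi$ in \eqref{eq:feshbach}, and write $\lambda=\lambda_\eps(\xi)$. Since $q(\xi)=1$ and $r_\xi-1=(1/m(\xi,z)-1)^{-1}$, we find from \eqref{eq:factor} that
\[
\int\frac{\dd\mu_\xi(\nu)}{\nu-z}=r_\xi-1+O(\vartheta|r_\xi|)=\frac\ii\eta\big(1+O(\sigma^2+\vartheta)\big).
\]
Multiply by $\eta$, take imaginary parts, and subtract from $1$. This yields
\[
\int\frac{(\nu-\lambda)^2}{(\nu-\lambda)^2+\eta^2}\dd\mu_\xi(\nu)\lesssim\sigma^2+\vartheta\lesssim\rho^{-1}\eps^{d_*}+\rho^{-3}\eps^d(1+t).
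\]
Since $\sqrt\lambda\simeq\rho$, we have $|\cos(t\sqrt\nu)-\cos(t\sqrt\lambda)|\lesssim\min\{1,|\nu-\lambda|/\eta\}$. The claim now follows from \eqref{eq:rep}.
\end{proof}

It remains to replace $\lambda_\eps$ by a polynomial. We do so by comparing two descriptions of the same wave, one at scale $\eps$ and one at scale $\eps/2$.

\begin{lemma}[Effective tensors]\label{lem:poly}
There are a positive definite quadratic form $P_2$ and a homogeneous polynomial $P_4$ of degree four, with $P_4=0$ for $d\le2$, such that
\[
|\lambda_\eps(\xi)-P_2(\xi)-\eps^2P_4(\xi)|\lesssim\eps^d\rho^{-4}\qquad\text{for }|\xi|\le8\rho .
\]
They do not depend on $\gamma$. We define $b=-P_4$.
\end{lemma}

\begin{proof}
Let $\rho\le|\xi|\le2\rho$, and put $s=\sqrt{\lambda_\eps(\xi)}$ and $s'=\frac12\sqrt{\lambda_{\eps/2}(2\xi)}$. Lemma~\ref{lem:plane} applies to both $(\eps,\xi)$ and $(\eps/2,2\xi)$. Moreover, $\cC_\eps(t,\xi)=\cC_{\eps/2}(t/2,2\xi)$, and $(\cC_\eps-w)^2\le\cE_\eps$ by \eqref{eq:rep}. Hence
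\[
(\cos ts-\cos ts')^2\lesssim\rho\qquad\text{for }0\le t\le T=\eps^{-d}\rho^5 .
\]
Since $T(s+s')\ge1$ and $\rho$ is small, Lemma~\ref{lem:cos} gives $|s-s'|\le1/T$. Thus
\begin{equation}\label{eq:twoscale}
\big|\lambda_\eps(\xi)-\tfrac14\lambda_{\eps/2}(2\xi)\big|\lesssim\eps^d\rho^{-4}\qquad\text{for }\rho\le|\xi|\le2\rho .
\end{equation}

Fix an integer $N\ge d/\gamma$. Write the Taylor polynomial of $\lambda_\eps$ of degree $N$ at the origin as $\sum_j\eps^{j-2}P_{j,\eps}$, with $P_{j,\eps}$ homogeneous of degree $j$. Only even $j\ge2$ occur. By Lemma~\ref{lem:disp}, the remainder is $O(\rho^{N+1})=O(\eps^d)$ for $|\xi|\le8\rho$. The Taylor polynomial of $\frac14\lambda_{\eps/2}(2\xi)$ is $\sum_j\eps^{j-2}P_{j,\eps/2}(\xi)$. Rescale the annulus in \eqref{eq:twoscale} and use the equivalence of norms on polynomials of degree at most $N$. This gives
\[
\|P_{j,\eps}-P_{j,\eps/2}\|\lesssim\eps^{\tau_j},\qquad\tau_j=d+2-j-\gamma(4+j),
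\]
where $\|\cdot\|$ denotes the maximum on the unit sphere.

For $j\le d+1$ we have $\tau_j>0$, so $P_{j,\eps}$ converges along dyadic $\eps$ to a limit $P_j$. For $j\ge d+2$ we have $\tau_j<0$, and we put $P_j=0$. In both cases, summing a geometric series gives $\|P_{j,\eps}-P_j\|\lesssim\eps^{\tau_j}$. Hence
\[
\eps^{j-2}|P_{j,\eps}(\xi)-P_j(\xi)|\lesssim\eps^d\rho^{-4}\qquad\text{for }|\xi|\le8\rho ,
\]
which proves the estimate. The form $P_2$ is positive definite by Lemma~\ref{lem:disp}. The limits do not depend on $\gamma$ because $\lambda_\eps$ does not.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume $\delta\le\frac9{10}$ and take $\gamma=\delta/9$. Let $\omega\ge0$ be any measurable function with
\begin{equation}\label{eq:admiss}
\omega(k)^2=P_2(k)+P_4(k)+O(|k|^{d+2})\qquad\text{as }k\to0 .
\end{equation}
We claim that there is $k_0\in(0,1)$ such that
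\begin{equation}\label{eq:micro}
\cE_1\big(\tau,k,\cos(\tau\omega(k))\big)\lesssim|k|^{-\delta}\big(|k|^{d_*}+|k|^{d+1}\tau\big)\qquad\text{for }0<|k|\le k_0,\ \tau\ge0 .
\end{equation}
Given $k$, choose a dyadic number $\eps'$ such that $\xi=k/\eps'$ satisfies $\rho/8\le|\xi|\le8\rho$ with $\rho=(\eps')^\gamma$. Put $t=\eps'\tau$. By Lemma~\ref{lem:poly} and \eqref{eq:admiss},
\[
\big|\sqrt{\lambda_{\eps'}(\xi)}-\omega(k)/\eps'\big|\lesssim(\eps')^d\rho^{-5}.
\]
Since $|\cos x-\cos y|^2\le2|x-y|$, Lemma~\ref{lem:plane} and \eqref{eq:rep} bound the left-hand side of \eqref{eq:micro} by a multiple of
\[
\rho^{-5}\big((\eps')^{d_*}+(\eps')^{d+1}\tau\big).
\]
Now $\eps'\simeq|k|/\rho$ and $\rho\gtrsim|k|^\gamma$, so \eqref{eq:micro} follows.

Let $\eps\in(0,1]$ be arbitrary, and split $\hat g$ at $|\xi|=k_0/\eps$. The high-frequency part has squared norm $O(\eps^{d+1})\|g\|_{H^{(d+1)/2}}^2$, and both propagators are contractions. For the low-frequency part use \eqref{eq:plancherel}, and \eqref{eq:micro} with $k=\eps\xi$ and $\tau=t/\eps$. This proves the asserted estimate with $\cos(t\omega(\eps D)/\eps)g$ in place of $\bar u_\eps(t)$.

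Take first $\omega=|P_2+P_4|^{1/2}$ and let $\eps\to0$ at fixed $t$. The estimate shows that $u_\eps(t)\to\cos(t\sqrt{P_2(D)})g$ in mean square. By (H1), the limit is $\cos(t\sqrt{a(D)})g$. Hence $P_2=a$. The function $\omega$ in \eqref{eq:omega} therefore satisfies \eqref{eq:admiss}, which completes the proof.
\end{proof}

\begin{remark}[Dispersion in three dimensions]
If $d=3$ and $b\ne0$, the dispersive term in \eqref{eq:eff} has an effect of order one at times of order $\eps^{-2}$. Theorem~\ref{thm:upper} shows that this effect occurs in the random medium, well before scattering destroys the coherent wave. Any other equation whose dispersion relation satisfies \eqref{eq:admiss} obeys the same error bound.
\end{remark}

\begin{remark}[Other data]\label{rem:data}
For zero initial displacement, initial velocity $v_0$ and source $f$, the velocity is
\[
\cos(t\sqrt{L_\eps})v_0+\int_0^t\cos\big((t-s)\sqrt{L_\eps}\big)f(s)\dd s .
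\]
By Minkowski's inequality, Theorem~\ref{thm:upper} applies to it, with the effective propagator \eqref{eq:omega} in both terms. The norm of $g$ is then replaced by $\|v_0\|_{H^{(d+1)/2}}+\|f\|_{L^1(0,t;H^{(d+1)/2})}$.
\end{remark}

\section{Example: the random checkerboard}\label{sec:example}

We now show that the time $\eps^{-d}$ cannot be exceeded. Let $\alpha<\beta$, let the $Z_n$ be uniformly distributed on $\{0,1\}$, and let $A=\alpha+(\beta-\alpha)Z_n$ on $n+Y$. In this section $\eps$ need not be dyadic, and constants may depend on $g$.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $g\ne0$ be a Schwartz function with compactly supported Fourier transform. There are $c,C,\eps_0>0$ such that
\[
\frac1T\int_0^T\E\|u_\eps(t)-w(t)\|_{L^2(\R^d)}^2\dd t\ge c\min\{1,\eps^dT\}-C\eps^2
\]
for all $\eps\le\eps_0$, all $T\ge1$, and every deterministic $w\in L^2(0,T;L^2(\R^d))$. The term $C\eps^2$ can be omitted if each $w(t)$ is a Fourier multiplier applied to $g$.
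\end{theorem}

\begin{proof}
Let $\eps$ be so small that $\hat g$ is supported in $\Omega_\eps$. By Lemma~\ref{lem:rep}, $w_*(t)=\cC_\eps(t,D)g$ is the orthogonal projection of $\E u_\eps(t)$ onto the frequencies in $\Omega_\eps$. So it minimizes the mean-square error among deterministic functions with such frequencies. The unrestricted minimizer is $\E u_\eps(t)$, and by conservation of energy
\[
\|\E u_\eps(t)-w_*(t)\|_{L^2}^2\lesssim\eps^2\,\E\|\nabla u_\eps(t)\|_{L^2}^2\lesssim\eps^2 .
\]
It therefore suffices to prove the bound for $w_*$ without the last term.

Fix $\xi_0\ne0$ with $\hat g(\xi_0)\ne0$. Let $B$ be a ball about $\xi_0$, of radius at most $|\xi_0|/2$, on which $|\hat g|\gtrsim1$. Its radius will be reduced once in Step~2. By \eqref{eq:plancherel}, we have to show that
\begin{equation}\label{eq:goal}
\fint_B\cV(\xi)\dd\xi\gtrsim\min\{1,\eps^dT\},\qquad\cV(\xi)=\frac1T\int_0^T\cE_\eps\big(t,\xi,\cC_\eps(t,\xi)\big)\dd t\in[0,1].
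\end{equation}
The function $\cV$ is continuous. So it suffices to prove \eqref{eq:goal} for the average over $B_\Lambda=B\cap\frac{2\pi}\Lambda\Z^d$, for all sufficiently large $\Lambda\in\eps\N$. We work in $\cH_0$ and put $\eta=1/T$ and $G=(1+L)^{-1}$.

\emph{Step 1: a small error forces a narrow spectral measure.}
For $\xi\in B_\Lambda$ we have
\[
\int\nu\dd\mu_\xi\le\beta|\xi|^2,\qquad\int(1+\nu)^{-1}\dd\mu_\xi\le(1+\alpha|\xi|^2)^{-1}.
\]
Hence $\mu_\xi(I)\gtrsim1$ for a fixed compact interval $I\subset(0,\infty)$. By \eqref{eq:rep},
\[
\cV(\xi)=\frac12\iint\frac1T\int_0^T\big(\cos(t\sqrt\nu)-\cos(t\sqrt{\nu'})\big)^2\dd t\dd\mu_\xi(\nu)\dd\mu_\xi(\nu').
\]
Averaging over $\nu'\in I$ and using Lemma~\ref{lem:cos}, we find $\nu_\xi\in I$ such that
\begin{equation}\label{eq:narrow}
\int\min\{1,(\nu-\nu_\xi)^2/\eta^2\}\dd\mu_\xi(\nu)\lesssim\cV(\xi).
\end{equation}
Let $|\operatorname{Im}z|=\eta$ and $|z-\nu_\xi|\le2\eta$. Then
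\begin{equation}\label{eq:split}
(\nu_\xi-z)R(z)e_\xi=(1+\nu_\xi)Ge_\xi+f(L)e_\xi,\qquad f(\nu)=\frac{(\nu_\xi-\nu)(1+z)}{(\nu-z)(1+\nu)} .
\end{equation}
Since $\nu|f(\nu)|^2\lesssim\min\{1,(\nu-\nu_\xi)^2/\eta^2\}$, \eqref{eq:narrow} gives
\begin{equation}\label{eq:small}
\E\|\nabla f(L)e_\xi\|^2\lesssim\cV(\xi).
\end{equation}

\emph{Step 2: one cell couples plane waves of nearly equal frequency.}
A superscript $0$ or $1$ now indicates that $Z_0$ is set to this value. For a random field $F$, write $[F]^2=\E\fint_{\eps Y}|F|^2$. Then $[F^0]^2+[F^1]^2=2[F]^2$. By stationarity, $[\nabla v]^2=\E\|\nabla v\|^2$ whenever $v$ is a function of $L$ applied to a plane wave. For $z\notin[0,\infty)$ and $\xi,k\in B_\Lambda$, the resolvent identity gives
\begin{equation}\label{eq:onecell}
\E\langle(R^0(z)-R^1(z))e_\xi,e_k\rangle=(\beta-\alpha)(\eps/\Lambda)^d\,J(\xi,k,z),
\end{equation}
where
\[
J(\xi,k,z)=\E\fint_{\eps Y}\nabla R^1(z)e_\xi\cdot\overline{\nabla R^0(\bar z)e_k}.
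\]

Consider first $z=-1$ and $k=\xi$. Insert $G^1e_\xi$ in the variational principle
\[
\langle G^0e_\xi,e_\xi\rangle=\max_v\big(2\operatorname{Re}\langle e_\xi,v\rangle-\|v\|^2-\langle A_\eps^0\nabla v,\nabla v\rangle\big).
\]
Together with \eqref{eq:onecell}, this gives $J(\xi,\xi,-1)\ge[\nabla G^1e_\xi]^2$. The energy estimate for $(G^0-G^1)e_\xi$ gives $[\nabla G^0e_\xi]\le(\beta/\alpha)[\nabla G^1e_\xi]$. Therefore
\[
J(\xi,\xi,-1)\gtrsim\E\|\nabla Ge_\xi\|^2\ge|\xi|^2\,\E|\langle Ge_\xi,e_\xi\rangle|^2\ge\frac{|\xi|^2}{(1+\beta|\xi|^2)^2}\gtrsim1 .
\]
Next, $\psi_k=\bar e_kGe_k$ is the periodic solution of $\psi_k-(\nabla+\ii k)\cdot A_\eps(\nabla+\ii k)\psi_k=1$. It is bounded and Lipschitz continuous in $k$ with respect to the norm $\|\psi\|+\|\nabla\psi\|$, and the fields $\psi_k$ are jointly stationary. Also $|e_k-e_\xi|\lesssim|k-\xi|$ on $\eps Y$. It follows that $[\nabla Ge_\xi]\lesssim1$ and $[\nabla Ge_k-\nabla Ge_\xi]\lesssim|k-\xi|$. After reducing the radius of $B$, independently of $\eps$, $T$ and $\Lambda$, we have
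\[
|J(\xi,k,-1)|\gtrsim1\qquad\text{for all }\xi,k\in B_\Lambda .
\]

Call $\xi\in B_\Lambda$ \emph{good} if $\cV(\xi)\le v_0$, where $v_0>0$ is a small constant. Let $\xi$ and $k$ be good with $|\nu_k-\nu_\xi|\le\eta$, and put $z=\nu_\xi+\ii\eta$. Apply \eqref{eq:split} and \eqref{eq:small} to $(\xi,z)$ and to $(k,\bar z)$. The Cauchy--Schwarz inequality gives
\[
|\nu_\xi-z|\,|\nu_k-z|\,|J(\xi,k,z)|\ge|J(\xi,k,-1)|-C\sqrt{v_0}\,.
\]
Fixing $v_0$ small enough, we conclude that $|J(\xi,k,z)|\gtrsim\eta^{-2}$.

\emph{Step 3: summation over cells and frequencies.}
Keep $\xi$, $k$ and $z$ as above. The variables $2Z_n-1$ are orthonormal and have mean zero. By \eqref{eq:onecell} and stationarity, the covariance of $\langle R(z)e_\xi,e_k\rangle$ with each of them has modulus $\frac12(\beta-\alpha)(\eps/\Lambda)^d|J(\xi,k,z)|$. There are $(\Lambda/\eps)^d$ of them, so Bessel's inequality yields
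\[
\Var\langle R(z)e_\xi,e_k\rangle\gtrsim(\eps/\Lambda)^d\eta^{-4}.
\]
On the other hand, Parseval's identity and \eqref{eq:narrow} give
\[
\sum_k\Var\langle R(z)e_\xi,e_k\rangle\le\E\big\|R(z)e_\xi-(\nu_\xi-z)^{-1}e_\xi\big\|^2\lesssim\eta^{-2}\cV(\xi).
\]
Hence every good $\xi$ satisfies
\begin{equation}\label{eq:count}
\cV(\xi)\gtrsim(\eps/\Lambda)^d\eta^{-2}\;\#\{k\text{ good}:|\nu_k-\nu_\xi|\le\eta\}.
\end{equation}

If fewer than half of the points of $B_\Lambda$ are good, the average of $\cV$ is at least $v_0/2$. Otherwise there are $\gtrsim\Lambda^d$ good points. Cover $I$ by $O(1/\eta)$ intervals of length $\eta$. By the Cauchy--Schwarz inequality, there are $\gtrsim\eta\Lambda^{2d}$ pairs of good points with $|\nu_k-\nu_\xi|\le\eta$. Summing \eqref{eq:count} shows that the average of $\cV$ is $\gtrsim\eps^d/\eta=\eps^dT$. In both cases \eqref{eq:goal} holds.
\end{proof}

\section{Conclusion}

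For locally generated random media of arbitrary contrast in dimensions up to three, a constant-coefficient equation of order at most four describes the wave until time $\eps^{-d+\delta}$, for every $\delta>0$. For the random checkerboard, no deterministic model remains accurate until time $\eps^{-d}$. This separates two regimes for multiscale computations. Before the Rayleigh time, it suffices to compute $\bar A$ and $b$ once and to discretize \eqref{eq:eff} by a standard method. After it, one needs a method that depends on the realization, such as those in \cite{KM25,KKMW26}.

The upper bound loses a factor $\eps^{-\delta}$ against the lower bound, and we do not know whether this factor can be removed. The results also do not describe the scattered field beyond the Rayleigh time, where a radiative transfer equation is expected.

\end{document}
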